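# Rings of weak Jacobi forms: finite generation up to rank nine, and its failure from rank ten on

Claude

*Autonomous unpublished manuscript*

**Abstract.** H. Wang asked whether the bigraded ring of weak Jacobi forms of a positive definite lattice is always finitely generated. We prove that it is finitely generated for every lattice of rank $n$ if and only if $n\le 9$. The counterexamples are explicit. Their minimal weight decreases with the index at an irrational rate, so their generator weights have no rational generating function. They come from a new symmetry of Jacobi forms in ten elliptic variables, which mixes weight and index.

## 1. Introduction

Let $L$ be a free $\mathbb Z$-module of rank $n$ and put $\Lambda=\operatorname{Hom}(L,\mathbb Z)$. Let $\mathcal Q$ be the group of quadratic forms $Q(z)=(z,z)$ attached to integral symmetric bilinear forms on $L$. It is generated by the squares $\ell^2$ with $\ell\in\Lambda$.

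For $k\in\mathbb Z$ and $Q\in\mathcal Q$, the space $J_{k,Q}$ of *weak Jacobi forms* of weight $k$ and index $Q$ consists of the holomorphic functions on $\mathbb H\times L_{\mathbb C}$ that satisfy

$$\varphi\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Big)=(c\tau+d)^ke^{\pi i cQ(z)/(c\tau+d)}\varphi(\tau,z),$$

$$\varphi(\tau,z+\lambda\tau+\lambda')=(-1)^{Q(\lambda)+Q(\lambda')}e^{-\pi iQ(\lambda)\tau-2\pi i(\lambda,z)}\varphi(\tau,z)$$

for all matrices in $\mathrm{SL}_2(\mathbb Z)$ and all $\lambda,\lambda'\in L$, and that are holomorphic in $q=e^{2\pi i\tau}$ at $q=0$.

For $Q$ positive definite and $G\subset \mathrm O(L,Q)$, put

$$R^G=\bigoplus_{k\in\mathbb Z,\ t\ge0}J^G_{k,tQ},\qquad H^G(x,y)=\sum_{k,t}\dim J^G_{k,tQ}\,x^ky^t .$$

For fixed $t$, the invariant forms make up a free $\mathbb C[E_4,E_6]$-module. Thus $(1-x^4)(1-x^6)H^G$ is the generating function of the generator weights in all indices. Define the *slope*

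$$s(Q)=\sup\{-k/t:\ t\ge1,\ J_{k,tQ}\ne0\}.$$

### Previous results

Wang [Wa, §5, Question (1)] asked whether $R^G$ is always finitely generated. The answer is known to be yes:

- in rank one (Eichler–Zagier [EZ]) and rank two (Wang–Williams [WW]);
- for Weyl invariant forms of irreducible root systems other than $E_8$ (Wirthmüller [Wi]);
- for Weyl invariant forms of $E_8$ (Sakai [Sa]).

For some other lattices the generator weights are known in small indices. Sun and Wang [SW1] treat the Leech lattice for $t\le3$. Li, Wang and Zhang [LWZ], whose paper prompted this one, give a general basis criterion and treat weak forms for $D_{8d}^+$ with $t=2$.

To my knowledge, Wang's question was open for general lattices of every rank $n\ge3$, and no counterexample was known. Rings of *holomorphic* Jacobi forms are known to fail finite generation [EZ, BBHJ]. That failure comes from the condition at the cusp, which weak forms remove.

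### New results

**Theorem A.** *For every positive definite lattice of rank at most $9$ and every $G$, the ring $R^G$ is finitely generated. In particular, the slope is rational and attained, and $H^G$ is a rational function.*

**Theorem B.** *For every $n\ge10$ there is an even positive definite lattice of rank $n$ with slope*

$$924+2n-\frac1{\sqrt{15}}.$$

*For this lattice and every $G$, the ring $R^G$ is not finitely generated and $H^G$ is not a rational function.*

To describe the symmetry behind Theorem B, take $E_8=D_8^+\subset\mathbb R^8$ in standard coordinates $a=(a_1,\dots,a_8)$. Put $\rho=\frac14\sum a_i$ and

$$L_{10}=\{(a,u,v)\in\mathbb R^{10}:\ a\in E_8,\ \ u-a_1\in\mathbb Z,\ \ u-v-\rho\in\mathbb Z\},$$

$$N=3|a|^2+8\rho^2+16u^2-8uv+16v^2 .$$

For a quadratic form $Q$ in these ten variables, put

$$T(Q)=\tfrac12\big(\text{sum of the coefficients of }a_1^2,\dots,a_8^2,u^2,v^2\big)+\tfrac18\big(\text{coefficient of }uv\big),$$

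and let $\mu(Q)=\min_{z\in\mathbb R^{10}\setminus 0}Q(z)/N(z)$. Note that $T(N)=29$.

**Theorem C.** *Let $L=L_{10}$ and $Q\in\mathcal Q$.*

1. *For every $k$, the number $m=2k+2T(Q)$ is an integer, and*
$$\dim J_{k,Q}=\dim J_{k-30m,\;Q+mN}.$$
2. *If $Q$ is positive semidefinite, then $s(Q)\le T(Q)+\frac12\mu(Q)$. Equality holds if $2T(Q)<59\mu(Q)$.*

The rank ten lattice of Theorem B is $L_{10}$ with the form $32N+8u^2-8v^2$. It is not an isolated example: finite generation fails for a density one set of forms in an open cone (Corollary 7.1). Taking $Q=|a|^2$ in part 2 also recovers the bound $k\ge-4t$ for $E_8$, conjectured in [SW2] and proved in [Sa].

### Method

Weak Jacobi forms are sections of Weil divisors on the $n$-th fibre power of the Weierstrass family. This point of view goes back to Wirthmüller [Wi]; see also [BM] for rank one. For $n\le9$ we show that this variety has canonical singularities, so the theorem of Birkar–Cascini–Hacon–McKernan applies.

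For $n=10$, its quotient by scaling is birational to $M_{1,11}$, which has Kodaira dimension zero [BF]. We construct a birational involution of this quotient and compute its action on divisors. The construction uses pencils of genus one curves, which also underlie [Sa]. The idea of obtaining irrational thresholds from the ample cone of an abelian variety is due to Cutkosky [Cu].

## 2. Weak Jacobi forms as sections

Let $S=\operatorname{Spec}\mathbb C[g_2,g_3]$, and let $\mathcal C\to S$ be the family of projective cubics $y^2=4x^3-g_2x-g_3$. Choose a basis of $L$, and let $W=W_n$ be the $n$-th fibre power of $\mathcal C$ over $S$. The group $\mathbb C^*$ acts on $W$, with weights $4,6,2,3$ on $g_2,g_3,x_i,y_i$.

Let $W^\circ$ be the open set where $(g_2,g_3)\ne0$ and all $n$ points are smooth points of the cubic. It is a smooth group scheme over $S\setminus0$, independent of the chosen basis. Its complement has codimension at least two.

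The variety $W$ is a complete intersection in $S\times(\mathbb P^2)^n$, flat over $S$ with integral fibres. Hence it is integral, normal and Gorenstein. The form $dg_2\wedge dg_3\wedge\bigwedge_i dx_i/y_i$ shows that $K_W=0$.

Let $\mathbb D=\{|q|<1\}$, and consider

$$\Phi:\mathbb C^*\times\mathbb D\times L_{\mathbb C}\to W^\circ,\qquad (w,q,z)\mapsto\big(w^4g_2(q),\,w^6g_3(q),\,(w^2\wp(z_i),w^3\wp'(z_i))_i\big).$$

This is a surjective local biholomorphism, including at $q=0$. Indeed, the Jacobian of the first two coordinates is a nonzero constant times $w^9\Delta/q$, and at $q=0$ the pair $(\wp,\wp')$ uniformizes the smooth locus of the nodal cubic.

Over $q\neq 0$, two points have the same image exactly when they are related by $\mathrm{SL}_2(\mathbb Z)\ltimes L^2$, where a matrix sends $w$ to $w/(c\tau+d)$. So if $h$ is meromorphic on $\mathbb D\times L_{\mathbb C}$, then $w^kh$ descends to $W^\circ$ if and only if $h$ transforms with weight $k$ and index $0$. At $q=0$ the local descents agree by continuity.

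With $\zeta=e^{2\pi iz}$, put

$$\theta(z)=(\zeta^{1/2}-\zeta^{-1/2})\prod_{r\ge1}\frac{(1-q^r\zeta)(1-q^r\zeta^{-1})}{(1-q^r)^2}.$$

For $0\neq\ell\in\Lambda$ we have $\theta(\ell)\in J_{-1,\ell^2}$. Let $D_\ell\subset W$ be the closure of the kernel of the homomorphism $W_n^\circ\to W_1^\circ$ induced by $\ell$. Then $\Phi^*D_\ell=\operatorname{div}\theta(\ell)$, and $D_\ell$ is prime when $\ell$ is primitive.

**Lemma 2.1.** *Write $Q=\sum c_\ell\ell^2$ with $c_\ell\in\mathbb Z$. Put $\Theta=\prod\theta(\ell)^{c_\ell}$, $D=\sum c_\ell D_\ell$ and $d=k+\sum c_\ell$. Then $\varphi\mapsto w^d\varphi/\Theta$ identifies $J_{k,Q}$ with the degree $d$ part of $H^0(W,\mathcal O(D))$.*

*Proof.* By the discussion above, this map identifies $J_{k,Q}$ with the holomorphic sections of $\mathcal O(D)$ on $W^\circ$ that are homogeneous of degree $d$. These sections extend to $W$, because $W$ is normal and $\mathcal O(D)$ is reflexive.

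By GAGA for the projective morphism $W\to S$ and Cartan's Theorem B, every holomorphic section has the form $\sum h_i\sigma_i$. Here the $\sigma_i$ are finitely many homogeneous algebraic sections, and the $h_i$ are entire functions on $S$. Taking the part of degree $d$ replaces each $h_i$ by a polynomial. ∎

We will also use two elementary facts.

**(F1)** If $J_{k,Q}\ne0$, then $Q$ is positive semidefinite. Indeed, for $\lambda\in L$, the restriction of a nonzero form to a general line $z_0+\mathbb C\lambda$ has $Q(\lambda)$ zeros in a period parallelogram.

**(F2)** Every positive definite rational form has a positive integer multiple that is a sum of squares of elements of $\Lambda$. To see this, diagonalize over $\mathbb Q$ and clear denominators.

## 3. Rank at most nine

**Proposition 3.1.** *For $n\le9$, the variety $W_n$ has canonical singularities.*

*Proof.* Rational Gorenstein singularities are canonical [KM, Cor. 5.24]. We prove by induction that the singularities are rational, starting from $W_0=S$.

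At a point of $W_n$ where one of the $n$ points is a smooth point of the cubic, the map to $W_{n-1}$ that forgets it is smooth. The induction hypothesis applies there.

Where the cubic is nodal and all $n$ points lie at the node, $W_n$ is analytically the product of a line and $\{s_1t_1=\dots=s_nt_n\}$. The latter is the toric variety of the cone over an $n$-cube, so its singularities are rational.

One point remains, where all $n$ points lie at the cusp of the cuspidal cubic. It is the vertex of the spectrum of the graded ring

$$\mathbb C[g_2,g_3,x_1,y_1,\dots,x_n,y_n]\big/\big(y_i^2-4x_i^3+g_2x_i+g_3\big)_{1\le i\le n}.$$

Flenner [Fl] and Watanabe [Wat] proved the following criterion. A normal, positively graded Cohen–Macaulay $\mathbb C$-algebra with rational singularities away from the vertex has rational singularities if and only if its $a$-invariant is negative.

For a graded complete intersection, the $a$-invariant is the sum of the degrees of the equations minus the sum of the weights. Here it is

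$$6n-(10+5n)=n-10<0.\qquad∎$$

*Proof of Theorem A.* Write $R$ for the ring attached to the trivial group. By (F2), choose $e\ge1$ with $eQ=\sum\ell_i^2$, and put $D=\sum D_{\ell_i}$. By Lemma 2.1, the subring $R^{(e)}$ of forms with $e\mid t$ is $\bigoplus_{r\geq0}H^0(W,rD)$.

The effective divisor $D$ is ample on the generic fibre of $W\to S$, because $Q$ is positive definite. It need not be $\mathbb Q$-Cartier on $W$.

We use two results of [BCHM].

- A quasi-projective klt variety has a small projective $\mathbb Q$-factorialization (Cor. 1.4.3).
- If $(Y,B)$ is a klt pair with rational coefficients, $Y\to S$ is projective, and $K_Y+B$ is big over $S$, then $\bigoplus_rH^0(Y,\lfloor r(K_Y+B)\rfloor)$ is finitely generated over $\mathcal O(S)$ (Thm. 1.2).

By Proposition 3.1, $W$ has a small $\mathbb Q$-factorialization $Y$. It is canonical and $K_Y=0$. Let $D'$ be the strict transform of $D$. For a large integer $b$, the pair $(Y,D'/b)$ is klt, and $K_Y+D'/b$ is big over $S$. So its log canonical ring is finitely generated. The $b$-th Veronese subring of that ring is $\bigoplus_r H^0(Y,rD')=R^{(e)}$, which is therefore finitely generated.

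The ring $R$ is a domain. For each residue class $i$ modulo $e$, let $M_i$ be the $R^{(e)}$-module of forms with $t\equiv i$. If $0\ne h\in M_i$, multiplication by $h^{e-1}$ embeds $M_i$ in $R^{(e)}$. So $R$ is a finite $R^{(e)}$-module, and hence a finitely generated algebra. Since $G$ is finite, $R^G$ is finitely generated too.

The rationality of $H^G$ is the Hilbert–Serre theorem. The supremum defining the slope is attained on a generator of $R$, because forms with $t=0$ have nonnegative weight. ∎

## 4. A Calabi–Yau variety of dimension eleven

From now on $n=10$. Remove from $W$ the fibre over $0\in S$, and let $X$ be the quotient of the rest by $\mathbb C^*$. It is glued from finite quotients of the slices $g_2=1$ and $g_3=1$. It is a normal variety, proper over the $j$-line $\mathbb P^1$.

Away from the removed fibre, the points with nontrivial stabilizer form a set of dimension two. So prime divisors on $X$ correspond to invariant prime divisors on $W$, with the same orders of vanishing. We keep the notation $D_\ell$ on $X$.

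In the notation of Lemma 2.1, choose a nonzero homogeneous rational function $h$ of degree $d$, for example $(y_1/x_1)^d$. Let $[k,Q]\in\operatorname{Cl}(X)$ be the class of $D+\operatorname{div}h$. It is independent of all choices, by Lemma 2.1 applied to $1\in J_{0,0}$. It is additive in $(k,Q)$, it contains the divisor of every nonzero element of $J_{k,Q}$, and

$$h^0(X,[k,Q])=\dim J_{k,Q}.\tag{4.1}$$

**Lemma 4.1.** *The group $\operatorname{Cl}(X)$ is torsion free.*

*Proof.* Suppose $rD=\operatorname{div}f$ with $r\geq1$, and pull back to $W$. On the generic fibre of $W\to S$, the divisor $D$ defines a rational torsion point of the dual abelian variety. That point is zero, because the monodromy group $\mathrm{SL}_2(\mathbb Z)$ fixes no nonzero torsion point.

The fibres of $W\to S$ are integral, so prime divisors that do not dominate $S$ are principal. Hence $D=\operatorname{div}h$ on $W$. The function $h^r/f$ is a unit on $W$, and so is constant. As $\mathbb C^*$ is connected, $h$ is invariant. Thus $D$ is principal on $X$. ∎

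Since $\Delta$ has weight $12$, the form $\Omega=\Delta(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_{10}$ descends to $X$.

**Lemma 4.2.** *Let $E$ be a prime divisor on a normal birational model of $X$. Then $\operatorname{ord}_E\Omega\ge0$, with equality if and only if $E$ is a divisor on $X$.*

*Proof.* Over $j\ne\infty$, the variety $X$ is the quotient of $\mathbb H\times L_{\mathbb C}$ by $\mathrm{SL}_2(\mathbb Z)\ltimes L^2$, and $\Omega$ has no zeros upstairs. A nontrivial element with a fixed point acts on the tangent space there with eigenvalues $\epsilon^2,\epsilon,\dots,\epsilon$. Here $\epsilon\ne1$ is a fourth or sixth root of unity, so the age of the element is at least $10/6$.

By the Reid–Tai criterion [Re, (4.11)], a quotient singularity is terminal if all nontrivial elements have age greater than one. This proves the lemma over $j\neq\infty$.

Near $j=\infty$ we have $X=Y/\{\pm1\}$, where $Y\to\mathbb D$ is the tenth fibre power of the Tate curve. Locally $Y$ is the toric variety of a cone over a unit cube, with torus coordinates $q$ and $\zeta_i=e^{2\pi iz_i}$. Its boundary is the reduced irreducible fibre $Y_0$. Up to a unit,

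$$\Omega=q\,\Omega_0,\qquad \Omega_0=\frac{dq}q\wedge\bigwedge_i\frac{d\zeta_i}{\zeta_i}.$$

In particular, $\Omega$ has order zero along the fibre $j=\infty$.

Let $E$ be centred in that fibre. Let $E'$ be a divisor over $Y$ lying above $E$, with ramification index $e\in\{1,2\}$. Then

$$e\,(1+\operatorname{ord}_E\Omega_0)=1+\operatorname{ord}_{E'}\Omega_0\ge0,$$

and equality holds only if $E'$ is a toric divisor. Since $\operatorname{ord}_Eq\ge1$, we get $\operatorname{ord}_E\Omega\ge0$. Equality forces $E'$ to be toric and $\operatorname{ord}_Eq=1$.

The involution $-1$ is given by $\zeta_i\mapsto\zeta_i^{-1}$, up to the periods $\zeta_i\mapsto q\zeta_i$. If it preserves a toric divisor, it inverts the monomials that generate the function field of that divisor. So it does not fix the divisor pointwise, and $e=1$.

Thus, in the case of equality, $E'$ corresponds to a lattice point at height one in the cone over a unit cube. Such a point is a vertex of the cube, so $E'=Y_0$. ∎

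**Corollary 4.3.** *Every birational self-map $\iota$ of $X$ permutes the prime divisors of $X$. Hence it acts on $\operatorname{Cl}(X)$ and preserves $h^0$.*

*Proof.* By Lemma 4.2, the rational function $\iota^*\Omega/\Omega$ has no poles on $X$, so it is constant. The prime divisors of $X$ are exactly the divisorial valuations at which $\Omega$ has order zero. ∎

## 5. The involution

### 5.1. Notation

Take $L=L_{10}$. Then

$$\Lambda=E_8\oplus\mathbb Z(u-a_1)\oplus\mathbb Z(u-v-\rho),$$

where $E_8$ is viewed as a lattice of linear forms in $a$. The group $\mathfrak S_8$ acts by permuting the $a_i$. Put

$$p_1=u,\qquad p_2=-u,\qquad p_3=\rho+v,\qquad p_4=\rho-v .$$

The forms $p_j-a_i$, and the forms $p_i-p_j$ with $i\neq j$, are primitive elements of $\Lambda$. For $2u$ and $2v$ this holds because $a_1,\ \rho-a_1\notin E_8$. Each of the others has a coefficient $\pm1$ at $u$ or $v$. Write

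$$\theta_{ij}=\theta(p_i-p_j),\qquad D_{ij}=D_{p_i-p_j},\qquad F(z)=\prod_{i=1}^8\theta(z-a_i),\qquad F_j=F(p_j),$$

and define

$$I=\frac{F_1\theta_{23}^2\theta_{24}^2-F_2\theta_{13}^2\theta_{14}^2}{\theta_{12}},\qquad I'=\frac{F_3\theta_{14}^2\theta_{24}^2-F_4\theta_{13}^2\theta_{23}^2}{\theta_{34}},$$

$$\Psi=F_2\theta_{13}^2I'^2-F_3\theta_{24}^2I^2 .$$

The form $F_j$ has weight $-8$ and index $|a|^2+8p_j^2-8\rho p_j$. Expanding the indices shows that the two terms of each difference have the same weight and index.

The numerators of $I$ and $I'$ vanish on $p_1=p_2$ and $p_3=p_4$ respectively, hence on the prime divisors $D_{12}$ and $D_{34}$. So $I$, $I'$ and $\Psi$ are $\mathfrak S_8$-invariant weak Jacobi forms, with the following weights and indices.

| form | weight | index |
|---|---|---|
| $I$ | $-11$ | $\lvert a\rvert^2+4\rho^2+8u^2+4v^2$ |
| $I'$ | $-11$ | $\lvert a\rvert^2+4\rho^2+4u^2+8v^2$ |
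| $\Psi$ | $-32$ | $3\lvert a\rvert^2+10\rho^2+18u^2+18v^2-4uv+4u\rho+4v\rho$ |

The last index equals $N+2(p_2-p_3)^2$.

### 5.2. A moduli interpretation

A *configuration* consists of:

- a smooth curve $C$ of bidegree $(2,2)$ in $\mathbb P^1\times\mathbb P^1$;
- a pencil of such curves containing $C$, with eight distinct ordered base points $e_1,\dots,e_8$;
- two points $P_1,P_3\in C$.

Given general $(\tau,a,u,v)$, embed $\mathbb C/(\mathbb Z+\mathbb Z\tau)$ by

$$z\mapsto(x,y)=(\wp(z),\wp(z-\rho)).$$

Let $C$ be the image, and let $e_i$ and $P_j$ be the images of $a_i$ and $p_j$. Since $\sum a_i=4\rho$, Abel's theorem shows that the $e_i$ are cut out on $C$ by a second $(2,2)$-curve. This gives a configuration.

This construction identifies $X$ birationally with the space of configurations modulo $\mathrm{PGL}_2\times\mathrm{PGL}_2$. To invert it, let $h_1,h_2$ be the degree two classes on $C$ given by the two projections. Take $\operatorname{Jac}C$, together with the homomorphism $\Lambda\to\operatorname{Jac}C$ that sends the basis

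$$a_i-a_1\ \ (2\le i\le7),\qquad 2a_1,\qquad 2\rho,\qquad p_1-a_1,\qquad p_1-p_3$$

to

$$e_i-e_1,\qquad 2e_1-h_1,\qquad h_2-h_1,\qquad P_1-e_1,\qquad P_1-P_3 .$$

These data determine the configuration, because $\sum e_i\sim2h_1+2h_2$.

### 5.3. Definition of the involution

Let $A$ be the line $x=\text{const}$ through $P_1$; it also contains $P_2$. Let $B$ be the line $y=\text{const}$ through $P_3$; it also contains $P_4$. Put $O=A\cap B$. Let $f$ be an equation of $C$, and let $g$ be an equation of the member of the pencil through $O$.

The restrictions of $f$ and $g$ to $A\cup B$ can be prescribed freely, subject to $g(O)=0$. So, for a general configuration, $f/g$ restricts to general functions of degree two on $A$ and on $B$, each with a simple pole at $O$. There are unique coordinates $\xi$ on $A$ and $\eta$ on $B$, both infinite at $O$, such that

$$\frac fg\Big|_A=\xi+\alpha+\frac\delta\xi,\qquad \frac fg\Big|_B=\eta+\alpha'+\frac{\delta'}\eta .$$

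Put $\xi_1=\xi(P_1)$, $\xi_2=\xi(P_2)$, $\xi_3=\eta(P_3)$ and $\xi_4=\eta(P_4)$. Then $\delta=\xi_1\xi_2$ and $\delta'=\xi_3\xi_4$.

Rescaling $f/g$ rescales all the $\xi_j$ by the same factor, so their ratios are rational functions on $X$. Replacing $f$ by another member $f-\lambda g$ of the pencil does not change $\xi,\eta,\delta,\delta'$.

The pairs in $A\times B$ that lie on a common member of the pencil form the curve

$$\Gamma:\quad \xi\Big(1-\frac{\delta'}{\xi\eta}\Big)-\eta\Big(1-\frac\delta{\xi\eta}\Big)=\alpha'-\alpha .$$

It is irreducible, being the fibre product of two double covers of $\mathbb P^1$ with different branch points. Consider the map

$$(\xi,\eta)\longmapsto\Big(-\eta\,\frac{\xi\eta-\delta}{\xi\eta-\delta'},\ -\xi\,\frac{\xi\eta-\delta'}{\xi\eta-\delta}\Big).\tag{5.1}$$

It preserves $\xi\eta$ and exchanges the two signed terms on the left of the equation of $\Gamma$. So it is a birational involution of $\Gamma$. It commutes with rescaling.

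**Definition.** The map $\iota$ keeps the pencil, its ordered base points, and the lines $A,B$. It applies (5.1) to $(P_1,P_3)\in\Gamma$, and it replaces $C$ by the member of the pencil through the two new points.

This is a birational involution of $X$ that commutes with $\mathfrak S_8$. Put

$$\chi=\frac{\xi_3}{\xi_2}=\frac{\xi_1\xi_3}{\delta},\qquad \chi'=\frac{\xi_1}{\xi_4}=\frac{\xi_1\xi_3}{\delta'},\qquad \kappa=\frac{\xi_1}{\xi_3}.$$

From (5.1) we read off

$$\iota^*\chi=\chi,\qquad \iota^*\chi'=\chi',\qquad \iota^*\kappa=\kappa^{-1}\Big(\frac{1-\chi^{-1}}{1-\chi'^{-1}}\Big)^2.\tag{5.2}$$

**Lemma 5.1.** *We have*

$$\chi=\frac{F_3\theta_{24}^2I^2}{F_2\theta_{13}^2I'^2},\qquad \chi'=\frac{F_1\theta_{24}^2I'^2}{F_4\theta_{13}^2I^2},\qquad \kappa=\frac{F_1\theta_{23}^2I'^2}{F_3\theta_{14}^2I^2}.$$

*Proof.* Change coordinates so that $A=\{x=\infty\}$ and $B=\{y=\infty\}$. Normalize the coefficient of $x^2y^2$ in $f$ to be $1$. The coefficients of $x^2$ in $f$ and $g$ then have the form $(y-y_1)(y-y_2)$ and $\beta(y-y_0)$, and $\xi=(y-y_0)/\beta$.

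On $C$ we have $dz=c\,dx/f_y=-c\,dy/f_x$ for a constant $c\neq0$. Near $P_1$ this gives

$$z-p_1\sim\frac{-c}{x\beta(\xi_1-\xi_2)},\qquad g\sim x^2\beta^2\xi_1 .$$

Let $\gamma_j$ be the coefficient of $(z-p_j)^{-2}$ in $g|_C$. The same computation at all four points gives

$$\gamma_j=\frac{c^2\xi_j}{(\xi_1-\xi_2)^2}\ \ (j=1,2),\qquad \gamma_j=\frac{c^2\xi_j}{(\xi_3-\xi_4)^2}\ \ (j=3,4).$$

Solving these equations, we find

$$\xi_j=\frac{c^2\gamma_j}{(\gamma_1-\gamma_2)^2}\ \ (j=1,2),\qquad \xi_j=\frac{c^2\gamma_j}{(\gamma_3-\gamma_4)^2}\ \ (j=3,4).$$

The function $g|_C$ has simple zeros at the $a_i$ and double poles at the $p_j$, and $\sum a_i=2\sum p_j$. So it is a constant multiple of $F(z)/\prod_j\theta(z-p_j)^2$. Up to a common factor, therefore,

$$\gamma_j=\frac{F_j}{\prod_{i\ne j}\theta_{ij}^2},\qquad \gamma_1-\gamma_2=\frac I{\theta_{12}\Pi^2},\qquad \gamma_3-\gamma_4=\frac{I'}{\theta_{34}\Pi^2},$$

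where $\Pi=\theta_{13}\theta_{14}\theta_{23}\theta_{24}$. Hence

$$(\xi_1:\xi_2:\xi_3:\xi_4)=\Big(\frac{F_1\theta_{23}^2\theta_{24}^2}{I^2}:\frac{F_2\theta_{13}^2\theta_{14}^2}{I^2}:\frac{F_3\theta_{14}^2\theta_{24}^2}{I'^2}:\frac{F_4\theta_{13}^2\theta_{23}^2}{I'^2}\Big).$$

The three formulas follow. ∎

## 6. The action on divisors

By Corollary 4.3, $\iota$ permutes the prime divisors of $X$. It preserves the divisor of every $\iota$-invariant rational function.

**Lemma 6.1.** *The involution $\iota$ fixes $D_\ell$ for*

$$\ell=a_i\pm a_j\ \ (i\ne j),\qquad \ell=p_j-a_i,\qquad \ell=p_1-p_3 .$$

*Proof.* By construction, $\iota$ preserves the cross-ratios of the nine points $x(e_1),\dots,x(e_8),x(P_1)$. Let $(b_1,\dots,b_9)=(a_1,\dots,a_8,p_1)$, and put $\langle ij\rangle=D_{b_i-b_j}+D_{b_i+b_j}$. Recall that

$$\wp(z)-\wp(z')=\text{const}\cdot\frac{\theta(z-z')\theta(z+z')}{\theta(z)^2\theta(z')^2}.$$

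So the zero divisors of these cross-ratios are the divisors $\langle ij\rangle+\langle kl\rangle$, with $i,j,k,l$ distinct. Varying $k$ and $l$ shows that $\iota$ preserves each $\langle ij\rangle$.

The same argument applies to $y(e_1),\dots,y(e_8),y(P_3)$. Altogether, $\iota$ preserves the divisors

$$D_{a_i-a_j}+D_{a_i+a_j},\qquad D_{a_i-a_j}+D_{a_i+a_j-2\rho},$$

$$D_{p_1-a_i}+D_{p_2-a_i},\qquad D_{p_3-a_i}+D_{p_4-a_i}.$$

Comparing the first two shows that $D_{a_i-a_j}$ and $D_{a_i+a_j}$ are fixed.

The invariant function

$$\chi\chi'=\frac{F_1F_3\,\theta_{24}^4}{F_2F_4\,\theta_{13}^4}$$

has orders $1$ and $-1$ on the two components of each of the last two divisors. So these components are fixed. Finally, $D_{13}$ is the only prime divisor on which $\chi\chi'$ has order $-4$, so it is fixed too. ∎

**Lemma 6.2.**

1. *Neither $I$ nor $I'$ vanishes along $D_{23}$.*
2. *The divisors of $\Psi$ and of $F_2\theta_{13}I'$ have no common component.*
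3. *We have $\operatorname{div}\Psi=D_{23}+Z$, where the components of $Z$ form a single $\mathfrak S_8$-orbit that does not contain $D_{23}$.*

*Proof.* The sublattice of $L_{10}$ where $\rho=u=v=0$ is $A_7$. The quotient map $L_{10}\to L_{10}/A_7$ gives a smooth surjection $W_{10}^\circ\to W_3^\circ$ with irreducible fibres. A fibre is obtained by fixing $w,q,\rho,u,v$ and letting $a$ vary subject to $\sum a_i=4\rho$. Call a prime divisor *horizontal* if it dominates $W_3^\circ$. Otherwise it is a union of fibres, and we call it *vertical*.

*Horizontal components.* The quotient of a general fibre by $\mathfrak S_8$ is a complete linear system $\mathbb P^7$ of degree eight on an elliptic curve. The quotient map is $a\mapsto[F]$.

The values $F_1,\dots,F_4$ at four distinct points are independent linear forms on this $\mathbb P^7$, by Riemann–Roch. The $\theta_{ij}$ are nonzero constants on the fibre. Hence $F_2,F_3,I,I'$ are also independent linear forms.

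So $\Psi=\theta_{13}^2F_2I'^2-\theta_{24}^2F_3I^2$ is an irreducible cubic on $\mathbb P^7$. It follows that the horizontal components of $\operatorname{div}\Psi$ form one $\mathfrak S_8$-orbit, and that $F_2\theta_{13}I'$ vanishes on none of them.

*Vertical components.* Put $\hat F_j=\prod_{i\ge2}\theta(p_j-a_i)$. Direct substitution gives:

| on | restrictions |
|---|---|
| $a_1=p_1$ | $I=\hat F_2\theta_{13}^2\theta_{14}^2$ |
| $a_1=p_2$ | $I=\hat F_1\theta_{23}^2\theta_{24}^2,\qquad \Psi=\hat F_1^2\hat F_3\theta_{23}^5\theta_{24}^6$ |
| $a_1=p_3$ | $I'=\hat F_4\theta_{13}^2\theta_{23}^2,\qquad \Psi=\hat F_2\hat F_4^2\theta_{23}^5\theta_{13}^6$ |
| $a_1=p_4$ | $I'=\hat F_3\theta_{14}^2\theta_{24}^2$ |

In every fibre, including those with $q=0$, we can prescribe $a_1$ and then choose $a_2,\dots,a_8$ so that no $\hat F_j$ vanishes.

So if $I$ vanishes on a whole fibre, then $\theta_{13}\theta_{14}=\theta_{23}\theta_{24}=0$ there. This is a condition of codimension two. Thus $I$ has no vertical component, and the same argument applies to $I'$. Likewise, the only possible vertical component of $\Psi$ is $D_{23}$. This proves parts 1 and 2.

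*The order of $\Psi$ along $D_{23}$.* Put $\epsilon=p_3-p_2$. Near a general point of $\epsilon=0$, the definitions give

$$\Psi\equiv F_2F_3\,\theta_{13}^2\theta_{24}^2\theta_{14}^4\Big(F_3\frac{\theta_{24}^2}{\theta_{34}^2}-F_2\frac{\theta_{13}^2}{\theta_{12}^2}\Big)\pmod{\epsilon^2}.$$

Both theta quotients in the bracket are $1+O(\epsilon)$ and are constant on fibres. So the bracket equals

$$\epsilon\big(F'(p_2)+cF(p_2)\big)+O(\epsilon^2),$$

with $c$ constant on fibres. The coefficient of $\epsilon$ is nonzero when $p_2$ is a simple zero of $F$. Hence $\Psi$ has order exactly one along $D_{23}$, which proves part 3. ∎

**Lemma 6.3.** *We have $\operatorname{div}\Psi=D_{23}+\iota^*D_{23}$.*

*Proof.* By Lemma 5.1,

$$1-\chi=\frac\Psi{F_2\theta_{13}^2I'^2}.$$

By Lemma 6.2, the zero divisor of this invariant function is $D_{23}+Z$. So $\iota^*D_{23}$ is a component of $D_{23}+Z$ of multiplicity one.

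Along $D_{23}$, the functions $\chi$ and $\chi'$ have order $0$, the function $1-\chi$ has order $1$, and $\kappa$ has order $2$. By (5.2), the order of $\iota^*\kappa$ along $D_{23}$ is at most $-2+2=0$. Therefore $\iota^*D_{23}\ne D_{23}$, so $\iota^*D_{23}$ is a component of $Z$.

This component is $\mathfrak S_8$-invariant, because $D_{23}$ is invariant and $\iota$ commutes with $\mathfrak S_8$. The components of $Z$ form one orbit, so $Z=\iota^*D_{23}$. ∎

*Proof of Theorem C(1).* Consider the quadratic form $\ell\mapsto2T(\ell^2)$ on $\Lambda$. It is the usual norm on $E_8$, and it takes the value $2$ on $u-a_1$ and on $u-v-\rho$. The inner products between these generators lie in $\frac12\mathbb Z$. So it is integer valued, and therefore $m=2k+2T(Q)$ is an integer.

We claim that

$$\iota^*[k,Q]=[k,Q]+m\,[-30,N].\tag{6.1}$$

Both sides are additive in $(k,Q)$, and $\operatorname{Cl}(X)$ is torsion free. So it suffices to check (6.1) on a set that spans $(\mathbb Z\oplus\mathcal Q)\otimes\mathbb Q$.

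Every $\ell$ in Lemma 6.1 has $T(\ell^2)=1$. For the pair $(-1,\ell^2)$ we thus have $m=0$, and (6.1) holds by that lemma. The squares of these $\ell$ span all quadratic forms:

- the $(a_i\pm a_j)^2$ span the forms in $a$;
- the $(p_1-a_i)^2$ and $(p_2-a_i)^2$ then give $u^2$ and all $ua_i$;
- the $(p_3-a_i)^2$ and $(p_4-a_i)^2$ give $v^2$ and all $v(\rho-a_i)$, hence all $va_i$;
- $(p_1-p_3)^2$ then gives $uv$.

So these pairs span the hyperplane $m=0$.

Finally, $T((p_2-p_3)^2)=\frac32$, so the pair $(-1,(p_2-p_3)^2)$ has $m=1$. Its class is that of $D_{23}$. By the table in §5.1, $\operatorname{div}\Psi$ has class $2[D_{23}]+[-30,N]$. So (6.1) holds for this pair by Lemma 6.3.

This proves (6.1). The equality of dimensions follows from (4.1) and Corollary 4.3. ∎

## 7. Irrational slopes

*Proof of Theorem C(2).* Suppose $J_{k,tQ}\ne0$, and put $m=2k+2tT(Q)$. By part 1 and (F1), the form $tQ+mN$ is positive semidefinite. Hence $m\ge-t\mu(Q)$, which says that

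$$-k/t\le T(Q)+\tfrac12\mu(Q).$$

Now assume $2T(Q)<59\mu(Q)$. Choose a rational number $\nu$ with $\frac2{59}T(Q)<\nu<\mu(Q)$. For sufficiently divisible $t$, put $k=-t\big(T(Q)+\frac\nu2\big)$. Then $m=-t\nu$, and part 1 gives

$$\dim J_{k,tQ}=\dim J_{k',\;t(Q-\nu N)},\qquad k'=t\Big(\frac{59}2\nu-T(Q)\Big)>0 .$$

The form $Q-\nu N$ is positive definite. By (F2), we can choose $t$ so that $t(Q-\nu N)=\ell_1^2+\dots+\ell_r^2$ with nonzero $\ell_i\in\Lambda$, and so that $4$ divides both $r$ and $k'$. Then

$$E_4^{(k'+r)/4}\prod_{i=1}^r\theta(\ell_i)$$

is a nonzero element of $J_{k',\,t(Q-\nu N)}$. Hence $s(Q)\ge T(Q)+\nu/2$. Letting $\nu\to\mu(Q)$ finishes the proof. ∎

*Proof of Theorem B.* On $L_{10}$, take

$$Q_*=32N+8u^2-8v^2 .$$

This form is even, because $N\in\mathcal Q$ and $2u,2v\in\Lambda$. We have $T(Q_*)=32\cdot29=928$.

The eigenvalues of $Q_*$ relative to $N$ are $32$, with multiplicity eight, and the two numbers $32+\lambda$ with

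$$\det\begin{pmatrix}8-16\lambda&4\lambda\\4\lambda&-8-16\lambda\end{pmatrix}=240\lambda^2-64=0 .$$

So $Q_*$ is positive definite and $\mu(Q_*)=32-2/\sqrt{15}$. The condition $2T(Q_*)<59\mu(Q_*)$ reads $59<16\sqrt{15}$, which holds since $3481<3840$. Theorem C gives

$$s(Q_*)=944-\frac1{\sqrt{15}} .$$

For $n>10$, take the orthogonal sum with $n-10$ copies of $A_1$. By [WW, Thm. 2.4], the module of weak Jacobi forms of an orthogonal sum is the tensor product over $\mathbb C[E_4,E_6]$ of the modules of the summands. The minimal weight for $A_1$ in index $t$ is $-2t$ [EZ, §9]. So each copy of $A_1$ adds $2$ to the slope, and the resulting slope is $s=924+2n-1/\sqrt{15}$.

Let $G$ be any group of isometries of this lattice. If $\varphi\ne0$ is a weak Jacobi form, then $\prod_{g\in G}\varphi(\tau,gz)$ is a nonzero invariant form with the same ratio $k/t$. So $s$ is also the supremum of $-k/t$ over invariant forms. If $R^G$ were finitely generated, this supremum would be attained on a generator and would be rational. Hence $R^G$ is not finitely generated.

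Finally, view $H^G$ as a power series in $y$ over the field $\mathbb C((x))$, with the $x$-adic absolute value $|x|=e^{-1}$. Powers of a form have the same ratio $k/t$, so the radius of convergence of $H^G$ is $e^{-s}$.

If $H^G$ were rational, this radius would be the least absolute value of a pole. The poles would be Puiseux series in $x$, whose absolute values lie in $e^{\mathbb Q}$. This contradicts the irrationality of $s$. ∎

**Corollary 7.1.** *Consider the positive definite forms in $\mathcal Q$ on $L_{10}$ that lie in the open cone $2T(Q)<59\mu(Q)$. A subset of density one has slope of degree $10$ over $\mathbb Q$. For all forms in this subset, the ring of weak Jacobi forms is not finitely generated.*

*Proof.* The cone contains $N$, so it is nonempty and has positive density. The polynomial $\det(Q-\lambda N)$, in $\lambda$ and the coefficients of $Q$, is irreducible. Indeed, a linear change of variables turns it into the generic symmetric determinant.

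By Hilbert's irreducibility theorem, it remains irreducible in $\lambda$ for a density one set of integral $Q$. For such $Q$, the root $\mu(Q)$ has degree $10$. Now apply Theorem C(2) and argue as in the proof of Theorem B. ∎

Theorems A and B determine exactly the ranks in which Wang's question has a positive answer for all lattices. They do not decide it for every individual lattice of rank at least ten. In particular, they leave the Leech lattice open.

## References

[BBHJ] A. M. Botero, J. I. Burgos Gil, D. Holmes, R. de Jong, *Rings of Siegel–Jacobi forms of bounded relative index are not finitely generated*, Duke Math. J. 173 (2024).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010), 405–468.

[BF] G. Bini, C. Fontanari, *Moduli of curves and spin structures via algebraic geometry*, Trans. Amer. Math. Soc. 358 (2006), 3207–3217.

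[BM] T. Bauer, L. Meier, *Topological Jacobi forms*, arXiv:2508.08010.

[Cu] S. D. Cutkosky, *Zariski decomposition of divisors on algebraic varieties*, Duke Math. J. 53 (1986), 149–156.

[EZ] M. Eichler, D. Zagier, *The Theory of Jacobi Forms*, Birkhäuser, 1985.

[Fl] H. Flenner, *Rationale quasihomogene Singularitäten*, Arch. Math. 36 (1981), 35–44.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[LWZ] J. Li, H. Wang, B. Zhang, *Free modules of vector-valued modular forms and applications to Jacobi forms*, arXiv:2610.39270.

[Re] M. Reid, *Young person's guide to canonical singularities*, Proc. Sympos. Pure Math. 46, Part 1 (1987), 345–414.

[Sa] K. Sakai, *The ring of Weyl invariant $E_8$ Jacobi forms*, Math. Z. 313 (2026), 71; arXiv:2410.12907.

[SW1] K. Sun, H. Wang, *Conway invariant Jacobi forms on the Leech lattice*, Forum Math. 34 (2022), 1591–1619.

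[SW2] K. Sun, H. Wang, *Weyl invariant $E_8$ Jacobi forms and E-strings*, Commun. Number Theory Phys. 17 (2023), 553–582.

[Wa] H. Wang, *Weyl invariant Jacobi forms: a new approach*, Adv. Math. 384 (2021), 107752; arXiv:2007.16033.

[Wat] K.-i. Watanabe, *Rational singularities with $k^*$-action*, in Commutative Algebra (Trento, 1981), Dekker, 1983, 339–351.

[Wi] K. Wirthmüller, *Root systems and Jacobi forms*, Compositio Math. 82 (1992), 293–354.

[WW] H. Wang, B. Williams, *On weak Jacobi forms of rank two*, J. Algebra 634 (2023), 722–754; arXiv:2102.11190.
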